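\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\large\bf The displacement of a driven tagged particle in the finite and
infinite Dyson models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The large time distribution of a tagged particle in Dyson's Brownian motion is
determined for every $\beta>0$, with an arbitrary constant force acting on the
particle. The moment generating function, at one or several times, is a product
of powers of the times and explicit gamma function amplitudes, up to a relative
error that decays like a power. This gives every cumulant including its constant
term, a Gaussian scaling limit, and an Einstein relation valid at all strengths
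of the force. The logarithmic variance found by Spohn and the Gaussian limit of
Osada and Suzuki concern $\beta=2$ and zero force. The proof rests on the fact
that the steady state seen from the driven particle is a circular Jacobi
ensemble, and on the closure of its equations in the stereographic coordinate.
\end{abstract}

\section{Introduction}

The subject of this work is the motion of one marked eigenvalue in Dyson's
Brownian motion \cite{D}. We take $N\ge2$ particles on a circle of circumference
$N$, so that the density is one, and label them so that
$x_0<\dots<x_{N-1}<x_0+N$. A constant force $f$ acts on the particle $x_0$ alone.
With $\omega=\pi/N$ and $\kappa(r)=\omega\cot\omega r$, the equations of motion are
\begin{equation}
 dx_j=\sqrt2\,dB_j+(b_j+f\delta_{j,0})\,dt,\qquad
 b_j=\beta\sum_{i\ne j}\kappa(x_j-x_i),
\label{sde}
\end{equation}
where the $B_j$ are independent standard Brownian motions. The initial state is
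the equilibrium for $f=0$, namely the circular $\beta$-ensemble $\mu_0$, whose
p.d.f.\ is proportional to
\begin{equation}
 \prod_{0\le i<j\le N-1}\sin^\beta\omega(x_j-x_i).
\end{equation}
Let $X(t)$ be the limit of $x_0(t)-x_0(0)$ as $N\to\infty$. We will check that
this limit exists, and that for $\beta\ge1$ it is the displacement in the
infinite system constructed by Tsai \cite{T}. The problem is to find the
distribution of $X(t)$ for large $t$.

For $\beta=2$ and $f=0$, Spohn \cite{S} showed that the variance grows like
$\log t$. Recently Osada and Suzuki \cite{OS} obtained a Gaussian scaling limit in
the same case. Both works use the determinantal structure special to $\beta=2$.
At that value there are also multi-time Fisher--Hartwig asymptotics for the
characteristic polynomial \cite{BF}. For gases with long range repulsion at other
temperatures, the tagged particle has been studied by fluctuating hydrodynamics
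\cite{DKM} and in a weak noise approximation \cite{TLS}. A driven particle has
been treated rigorously in the exclusion process \cite{LOV}, where the
displacement is of order $\sqrt t$ and is not linear in the force. To our
knowledge the tagged particle problem for the infinite Dyson model has remained
open for general $\beta$, and the driven problem for every $\beta$.

Our approach comes from the study of gap probabilities by Witte and Forrester
\cite{WF}. They use the fact that a circular ensemble viewed from one of its
eigenvalues is a circular Jacobi ensemble. A stereographic projection turns this
into the Cauchy ensemble, which is classical and so leads to closed differential
equations. Both steps are useful here. The force on $x_0$ just gives the Jacobi
parameter an imaginary part, so the steady state at finite $N$ is solvable. In
the stereographic coordinate the interaction factorises, and this lets us carry
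the steady state information back from $t=\infty$ to times independent of $N$.

To state the outcome put $\nu=1/(\beta\pi^2)$ and
\begin{equation}
 A(\theta)=\lim_{N\to\infty}N^{-\nu\theta^2/2}\prod_{j=1}^{N-1}
 \frac{\Gamma(1+\beta j/2)^2}
 {\Gamma(1+\beta j/2+i\theta/2\pi)\,\Gamma(1+\beta j/2-i\theta/2\pi)} .
\label{A}
\end{equation}
We prove that for all $\beta>0$ and all real $f$ and $\theta$,
\begin{equation}
 \E\,e^{\theta X(t)}=\frac{A(\theta)A(\theta+f)}{A(f)}\,
 (2\pi^2\beta t)^{\nu\theta(\theta+f)}\left(1+O(t^{-1/9})\right),
 \qquad t\to\infty .
\label{main}
\end{equation}
Proposition \ref{p-main} gives the corresponding formula for any number of times.
We believe the amplitude in (\ref{main}) to be new even for $\beta=2$, $f=0$.

Several other ingredients are borrowed. Expressing correlations through the
linearised flow goes back to Helffer and Sj\"ostrand \cite{HS}. The approximation
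of that flow by a Poisson kernel underlies the fixed energy universality theorems
of \cite{BEYY,LSY}, and the observable we follow along characteristics is the
circular form of one introduced by Bourgade \cite{B}. What is needed here, and
proved below, is a version uniform in $N$ at fixed microscopic time, valid also
when particles collide ($\beta<1$), and valid under exponential tilting.

Section 2 treats the steady state and the stereographic coordinate. In Section 3
the logarithmic derivative of the generating function is expressed through a
response function, whose asymptotics are found in Section 4. In Section 5 we
integrate this relation, take the thermodynamic limit and extract the cumulants.

\section{The Driven Particle and the Cauchy Ensemble}

Let $\Omega$ be the set of ordered configurations, with two of them identified if
they differ by adding a multiple of $N$ to all coordinates. Displacements are
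measured along continuous lifts. Define
\begin{equation}
 u(x)=x_0-\frac1N\sum_{j=0}^{N-1}x_j+\frac{N-1}2,\qquad
 \partial_ju=\delta_{j,0}-\frac1N .
\label{u}
\end{equation}
This is a bounded function of the gaps. Since $\sum_jb_j=0$, the centre of mass
in (\ref{sde}) is a Brownian motion with drift $f/N$ and variance $2t/N$,
independent of the gaps. Subtracting $ft/N$ from every coordinate gives
\begin{equation}
 dx=\sqrt2\,dB+(b+f\nabla u)\,dt .
\label{sde2}
\end{equation}
This is the Langevin equation for the probability measure
\begin{equation}
 \mu_f=\frac{e^{fu}}{M_N(f)}\,\mu_0,\qquad M_N(\theta)=\int e^{\theta u}\,d\mu_0 .
\end{equation}

Measure angles from the tagged particle, $\phi_j=2\pi(x_j-x_0)/N$, and set
$\lambda_j=\cot(\phi_j/2)$. Then $\pi u=\sum_{j\ge1}\arctan\lambda_j$, and under
$\mu_f$ the $\lambda_j$ have p.d.f.\ proportional to
\begin{equation}
 \prod_{j=1}^{N-1}\frac{e^{(f/\pi)\arctan\lambda_j}}
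 {(1+\lambda_j^2)^{1+\beta(N-1)/2}}\prod_{1\le j<k\le N-1}|\lambda_k-\lambda_j|^\beta .
\label{cauchy}
\end{equation}
For $\beta=2$, $f=0$ this is the case $a=1$ of the Cauchy ensemble in \cite{WF}.
In general it is the image of the circular Jacobi ensemble with complex parameter
\cite{BNR}, and its normalisation is known.

\begin{lemma}\label{l-morris}
$M_N(\theta)$ is the product over $1\le j\le N-1$ in (\ref{A}). The limit $A$ is an
even entire function without zeros in $|\im\theta|\le2\pi$.
\end{lemma}
Proof - The Morris integral \cite[Ch.~4]{F} states that for $\operatorname{Re}(a+b)>-1$
\begin{multline*}
 \int_{[-\frac12,\frac12]^n}\prod_{l=1}^ne^{\pi i(a-b)y_l}|1+e^{2\pi iy_l}|^{a+b}
 \prod_{j<k}|e^{2\pi iy_k}-e^{2\pi iy_j}|^\beta\,dy\\
 =\prod_{j=0}^{n-1}\frac{\Gamma(1+a+b+\beta j/2)\,\Gamma(1+\beta(j+1)/2)}
 {\Gamma(1+a+\beta j/2)\,\Gamma(1+b+\beta j/2)\,\Gamma(1+\beta/2)} .
\end{multline*}
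Take $n=N-1$ and $y_l=(\phi_l-\pi)/2\pi$, so that $u=-\sum y_l$, and take
$a,b=\beta/2\pm i\theta/2\pi$. This gives the product. By Stirling's formula the
logarithm of its $j$th factor is $\nu\theta^2/2j+O(j^{-2})$, locally uniformly in
$\theta$, and the remaining claims follow. $\square$

\medskip
We next use the stereographic coordinate with its pole moved off the circle.

\begin{definition}
For $\im z=\eta>0$ and real $r$ let
\begin{equation}
 h_z(r)=\kappa(r-z)-i\omega=\frac{2i\omega}{e^{2i\omega(r-z)}-1},\qquad
 D(z)=\sum_{j=0}^{N-1}h_z(x_j).
\end{equation}
The periodic Cauchy weight $K_\eta$ and the rate $c$ are
\begin{equation}
\begin{split}
 K_\eta(r)&=\frac1\pi\sum_{m\in\mathbb Z}\frac{\eta}{(r+mN)^2+\eta^2}
 =\frac1N\,\frac{\sinh2\omega\eta}{\cosh2\omega\eta-\cos2\omega r},\\
 c(r)&=-\beta\kappa'(r)=\sum_{m\in\mathbb Z}\frac{\beta}{(r+mN)^2}.
\end{split}
\label{K}
\end{equation}
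\end{definition}
Thus $\im h_{y+i\eta}(r)=\pi K_\eta(r-y)-\omega$. These formulas and Cauchy's
estimates give, uniformly in $N$,
\begin{equation}
 |h_z|\le\frac1\eta,\quad |h_z^{(k)}|\le\frac{C_k}{\eta^{k+1}},\quad
 |h'_{y+i\eta}(r)|\le\frac\pi\eta K_\eta(r-y),\quad
 K_\eta\le\frac{\eta}{\pi\beta}\,c .
\label{bounds}
\end{equation}
In particular $|K_\eta-1/N|\le1/(\pi\eta)$, and the first derivatives of
$K_\eta(r)$ in $r$ and $\eta$ are $O(\eta^{-2})$.

\begin{lemma}\label{l-close}
With $h=h_z$ and $D=D(z)$,
\begin{equation}
 \sum_j\big(h'(x_j)+b_jh(x_j)\big)
 =-\frac\beta2D(D+2\pi i)+\Big(1-\frac\beta2\Big)\sum_jh'(x_j).
\label{close}
\end{equation}
\end{lemma}
Proof - Write $\kappa_j=\kappa(x_j-z)$. The addition formula for the cotangent
reads $(\kappa_j-\kappa_i)\kappa(x_j-x_i)=-(\kappa_i\kappa_j+\omega^2)$, and also
$h'(x_j)=-(\kappa_j^2+\omega^2)$. Symmetrise the sum $\sum_jb_jh(x_j)$, restore the
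diagonal terms and use $\sum_j\kappa_j=D+i\pi$. $\square$

\medskip
The first consequence is a local law. The argument is that of Bourgade, Mody and
Pain \cite{BMP}, applied in the frame of the tagged particle.

\begin{proposition}\label{p-local}
Let $e^\Lambda\mu_0$ be a probability measure with $\Lambda$ Lipschitz and
$\sum_j|\partial_j\Lambda|\le L$. Under this measure, for all $q\ge1$ and $\im z>0$,
\begin{equation}
 \|D(x_0+z)\|_q\le C(\beta,L,q)/\im z .
\label{local}
\end{equation}
\end{proposition}
Proof - Write $\eta=\im z$, $D=D(x_0+z)$ and $Y_j=h_z(x_j-x_0)$. For an integer
$m\ge1$ put $\Psi=\bar D|D|^{2m-2}/(D+2\pi i)$. The density vanishes on the boundary
of $\Omega$, so integration by parts gives
\[
 \E\Big[\Psi\sum_j\big(\partial_jY_j+b_jY_j+Y_j\partial_j\Lambda\big)+Y\cdot\nabla\Psi\Big]=0 .
\]
Here $\sum_j(\partial_jY_j+b_jY_j)$ equals (\ref{close}), taken at $x_0+z$, minus
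$h_z'(0)$. Since $\im D>-\pi$ we have $|D+2\pi i|\ge\max(\pi,|D|)$. By
(\ref{bounds}), $|Y_j|\le1/\eta$ and $\sum_j|h_z'(x_j-x_0)|\le|D+2\pi i|/\eta$.
Hence $|Y\cdot\nabla\Psi|\le C\eta^{-2}|D|^{2m-2}$, and
\[
 \E|D|^{2m}\le C\eta^{-1}\E|D|^{2m-1}+C\eta^{-2}\E|D|^{2m-2}.
\]
H\"older's inequality completes the proof. $\square$

\section{The General Formalism}

C\'epa and L\'epingle \cite{CL} showed that for every $\beta>0$ and every starting
point in $\bar\Omega$ the equations with $f=0$ have a unique strong solution in
$\bar\Omega$, for which each $\kappa(x_j-x_i)$ is locally integrable in time. By
Girsanov's theorem the same is true with a constant drift added. In particular
$x(t)\in\Omega$ for almost every $t$. In this section and the next we work with
(\ref{sde2}), and $P_t$ denotes its semigroup.

\begin{definition}
For $s\le t$ the response matrix is
$J_{s,t}(i,j)=\partial x_i(t)/\partial x_j(s)$, the noise being held fixed. We put
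\begin{equation}
 p_j(t)=J_{0,t}(j,0),\qquad
 \mathcal E(t)=\sum_{i<j}c\big(x_j(t)-x_i(t)\big)\big(p_i(t)-p_j(t)\big)^2 ,
\end{equation}
and write $|p|$ for the Euclidean norm.
\end{definition}

\begin{proposition}\label{p-flow}
The measure $\mu_f$ is reversible, and the flow is a contraction in the maximum
norm. For the stationary process and fixed times $r\le s\le t$, the following hold
almost surely.
\begin{enumerate}
\item[(i)] $J_{s,t}$ exists and is doubly stochastic, and $J_{r,t}=J_{s,t}J_{r,s}$.
\item[(ii)] $J_{s,t}$ is a function of the path on $[s,t]$, and reversing that path
transposes it.
\item[(iii)] If $s\ge0$, then $|p(t)|^2+2\int_s^t\mathcal E\le|p(s)|^2$.
\end{enumerate}
Moreover, for Lipschitz functions $F,G$, in $L^2(\mu_f)$,
\begin{equation}
 \langle F,P_tG\rangle=\langle F,G\rangle-\int_0^t\langle\nabla F,\nabla P_sG\rangle\,ds .
\label{dirichlet}
\end{equation}
\end{proposition}
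Proof - The drift is $-\nabla H$, where $H=\sum_{i<j}V(x_j-x_i)-fu$ and
$V(r)=-\beta\log\sin\omega r$. Define $H_n$ on all of $\mathbb R^N$ by replacing $V$
with $V_n$, where $V_n''=\min(V'',n)$ on $(0,N)$, $V_n''=n$ elsewhere, and
$V_n(N/2)=V_n'(N/2)=0$. The corresponding diffusion $x^n$ is reversible and
satisfies (\ref{dirichlet}). Its equilibrium tends to $\mu_f$ in total variation.
Its response matrix solves $\dot J^n=-H_n''(x^n)J^n$, and $-H_n''$ is symmetric with
non-negative off-diagonal entries and zero row sums. So (i), (ii) and the
contraction property hold for $x^n$.

Give $x$ and $x^n$ the same noise and starting point. By convexity of $H_n$,
\[
 |x(t)-x^n(t)|\le\int_0^t|\nabla H-\nabla H_n|(x(s))\,ds ,
\]
which tends to zero by dominated convergence because $|V_n'|\le|V'|$ on $(0,N)$.
The flows are contractions, so almost surely they converge uniformly in the
starting point. The limit flow is a contraction, hence differentiable at almost
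every starting point, and $J^n\to J$ weakly-$*$ as functions of that point. This
gives reversibility, (\ref{dirichlet}) and double stochasticity. The chain rule
applies because $x(s)$ has a density and is independent of the later noise.

The noise can be recovered from the path, so $J$ is a function of the path. Let
$\bar x$ denote the reversed path. For bounded continuous $\Psi$, the identity
$\E[\Psi(x^n)J^n]=\E[\Psi(\bar x^n)(J^n)^T]$ passes to the limit, since $J^n$ is
bounded and converges weakly while the other factors converge strongly. This
proves (ii).

Finally, the difference $d=x'-x$ of two solutions with the same noise obeys
\begin{equation}
 \frac{d}{dt}|d|^2=-2\sum_{i<j}\bar c_{ij}(d_i-d_j)^2 ,
\label{two}
\end{equation}
where $\bar c_{ij}$ is the mean of $c$ between $x_j-x_i$ and $x_j'-x_i'$. Take
$d_j(0)=\epsilon\delta_{j,0}$, divide by $\epsilon^2$ and use Fatou's lemma to
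obtain (iii). $\square$

\medskip
Since $c\ge\beta\omega^2$, (\ref{two}) shows that the gaps forget their initial values
exponentially fast at fixed $N$, and that
\begin{equation}
 |p_0(t)-1/N|\le e^{-\pi^2\beta t/N}.
\label{gap}
\end{equation}

\begin{definition}
For the stationary process, real $\theta_1,\dots,\theta_n$ and times
$t_1<\dots<t_n$, let
\begin{equation}
 Z=\E\exp\sum_{a=1}^n\theta_au(x(t_a)).
\end{equation}
Let $Q$ be the law with density $Z^{-1}\exp\sum_a\theta_au(x(t_a))$ relative to the
stationary law.
\end{definition}
From now on constants may depend on $\beta$ and on an upper bound for
$|f|+\sum_a|\theta_a|$, but not on $N$ or the $t_a$. The family of laws $Q$ is
preserved by shifting and reversing time.

\begin{proposition}\label{p-logder}
$Z$ is absolutely continuous in $t_1<t_2$, and almost everywhere
\begin{equation}
 \frac{\partial}{\partial t_1}\log Z
 =\theta_1\sum_{a=2}^n\theta_a\Big(\E_QJ_{t_1,t_a}(0,0)-\frac1N\Big).
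\label{logder}
\end{equation}
\end{proposition}
Proof - We have $Z=\langle e^{\theta_1u},P_{t_2-t_1}G\rangle$ with $G$ Lipschitz and
independent of $t_1$. Apply (\ref{dirichlet}) and differentiate the flow under the
expectation. By (\ref{u}) and double stochasticity,
$\nabla u\cdot J\nabla u=J(0,0)-1/N$. $\square$

\medskip
The tilt acts on the particles like a force of bounded total size.

\begin{proposition}\label{p-tilt}
Under $Q$ the bound (\ref{local}) holds at every time, and
\begin{equation}
 dx=\sqrt2\,dW+(b+g)\,dt,\qquad\sum_j|g_j|\le C,
\label{tilt}
\end{equation}
with $W$ a Brownian motion. The displacement $\xi(t)=x_0(t)-x_0(0)$ satisfies
$\|\xi(t)\|_q\le C_q(1+t)$ and
\begin{equation}
 \E_Q|\xi(t)|\le C\sqrt t+\sum_a|\theta_a|\int_0^t
 \E_Q\Big|J_{s\wedge t_a,s\vee t_a}(0,0)-\frac1N\Big|\,ds .
\label{disp}
\end{equation}
\end{proposition}
Proof - Let $F_s^+(x)$ be the expectation of $\exp\sum_{t_a>s}\theta_au(x(t_a))$ given
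$x(s)=x$, and define $F_s^-$ likewise with $t_a\le s$. By the contraction property
and reversibility, $\sum_j|\partial_j\log F_s^\pm|\le2\sum_a|\theta_a|$. The law of
$x(s)$ under $Q$ is proportional to $F_s^-F_s^+e^{fu}\mu_0$, so Proposition
\ref{p-local} applies.

Between consecutive $t_a$ the function $F^+$ is space-time harmonic, hence smooth in
$\Omega$ by interior parabolic regularity. The martingale $F_s^+(x(s))$ is a stochastic
integral against $B$. Its integrand is $\sqrt2\,\nabla F_s^+$ when $x(s)\in\Omega$,
that is for almost all $s$. Girsanov's theorem gives (\ref{tilt}) with
$g=f\nabla u+2\nabla\log F_s^+$.

The reversed path satisfies the same equation with $F^-$ and another Brownian motion
$\bar W$. Subtracting the two, as in \cite{LZ}, removes $b$ and $f$:
\begin{equation}
 \xi(t)=\frac{W_0(t)-\bar W_0(t)}{\sqrt2}
 +\int_0^t\partial_0\big(\log F_s^+-\log F_s^-\big)(x(s))\,ds .
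\label{fb}
\end{equation}
This gives the moment bound. It also gives (\ref{disp}), because
\[
 \partial_0\log F_s^+(x(s))=\sum_{t_a>s}\theta_a\,
 \E_Q\big[J_{s,t_a}(0,0)-1/N\mid x(s)\big],
\]
and similarly for $F^-$ by Proposition \ref{p-flow}(ii). $\square$

\medskip
Lemma \ref{l-close} now gives an equation for the response with no singular terms.
We write $D_r$ for $D$ evaluated on $x(r)$.

\begin{proposition}\label{p-char}
Fix $y\in\mathbb R$ and $s,\eta>0$. For $0\le r\le s$ put $\eta_r=\eta+\pi\beta(s-r)$
and $z_r=x_0(0)+y+i\eta_r$. Under $Q$, with $h=h_{z_r}$,
\begin{multline}
 d\sum_jp_jh(x_j)=\sqrt2\sum_jp_jh'(x_j)\,dW_j\\
 +\sum_jp_j\Big[\big(g_j-\beta D_r(z_r)\big)h'(x_j)
 +\Big(1-\frac\beta2\Big)h''(x_j)\Big]dr .
\label{char}
\end{multline}
\end{proposition}
Proof - Condition on $x(0)$ and hold $z_r$ fixed as a function of $r$. The function
$\varphi_z(v)=\log(1-e^{-2i\omega(v-z)})$ is a primitive of $h_z$, and
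$\partial_r\varphi_{z_r}=i\pi\beta h_{z_r}$. This cancels the term linear in $D$ in
(\ref{close}). So It\^o's formula gives, for any solution of (\ref{sde2}),
\begin{multline*}
 d\sum_j\varphi_{z_r}(x_j)=\sum_jh(x_j)\big(\sqrt2\,dB_j+f\partial_ju\,dr\big)\\
 +\Big[-\frac\beta2D_r(z_r)^2+\Big(1-\frac\beta2\Big)\sum_jh'(x_j)\Big]dr .
\end{multline*}
All coefficients are smooth on $\bar\Omega$ and the flow is a contraction. We may
therefore differentiate with respect to the initial value of $x_0$, using dominated
convergence for ordinary and stochastic integrals. Then substitute
$\sqrt2\,dB+f\nabla u\,dr=\sqrt2\,dW+g\,dr$. $\square$

\section{The Response Function}

In this section all expectations refer to $Q$. We evaluate the right-hand side of
(\ref{logder}) with an error that is integrable in time.

\begin{proposition}\label{p-resp}
For all $N\ge2$, real $s$ and $t\ge1$,
\begin{equation}
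 \E\big|J_{s,s+t}(0,0)-K_{\pi\beta t}(0)\big|\le Ct^{-10/9}.
\label{resp}
\end{equation}
\end{proposition}

By a time shift we may take the interval to be $[0,t]$. Write $\alpha\prec\alpha'$ if
$\alpha\le C_\epsilon t^\epsilon\alpha'$ for every $\epsilon>0$. The main step is to show
\begin{equation}
 \E\big|J_{0,t}(0,0)-K_{\pi\beta t}(\xi(t))\big|\prec t^{-9/8}.
\label{first}
\end{equation}
This is trivial for bounded $t$, and follows from (\ref{gap}) and (\ref{K}) if
$t\ge N\log^2t$. So we assume that $t$ is large and $t\le N\log^2t$. Then
$K_\eta(0)\prec1/\eta$ whenever $\eta=O(t)$.

Put $y_0=x_0(0)$ and $R=t^4$. Call $j$ \emph{near} at time $r$ if the distance on the
circle from $x_j(r)$ to $y_0$ is at most $R$, and \emph{far} otherwise. Define
\begin{align*}
 m(r)&=\sum_{j\ \rm far}p_j(r),\qquad
 \Delta_r(\eta)=\sup_{|y|\le R}|D_r(y_0+y+i\eta)|,\\
 e_s(y,\eta)&=\sum_jp_j(s)K_\eta\big(x_j(s)-y_0-y\big)-K_{\eta+\pi\beta s}(y).
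\end{align*}
Recall that $p$ is a probability vector. The imaginary part of (\ref{char}) gives
\begin{equation}
 |e_s(y,\eta)|\le|\mathcal M(y)|
 +C\int_0^s\big(|p(r)|+\Delta_r(\eta_r)+\eta_r^{-1}\big)\frac{dr}{\eta_r^2},
\label{err}
\end{equation}
where $\mathcal M(y)$ is a stochastic integral with quadratic variation at most
$C\int_0^s\eta_r^{-4}dr$.

\subsection{Preliminary Bounds}

\begin{lemma}\label{l-far}
For $0\le r\le t$, $\eta\ge4$ and each fixed $q$, we have
$\|\Delta_r(\eta)\|_q\prec1/\eta$ and $\E\,m(r)\le Ct^{-3}$.
\end{lemma}
Proof - The function $|D_r|^{2q}$ is subharmonic. Covering by unit discs and using
(\ref{local}), we get for every integer $k$
\[
 \E\sup_{|y+k|\le R+1}|D_r(x_0(r)+y+i\eta)|^{2q}\le C_qR\,\eta^{-2q}.
\]
The fourth moment bound on $\xi(r)$ gives $\sum_kQ(k\le\xi(r)<k+1)^{1/2}\le Ct$. Splitting
according to $k$ and using the Cauchy--Schwarz inequality,
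$\E\,\Delta_r(\eta)^q\le C_qtR^{1/2}\eta^{-q}$. As $q$ may be taken arbitrarily large, the
first claim follows.

For the second we may suppose $R<N/2$. By (\ref{err}), $\E|e_r(0,R)|\le Ct/R^2$. Also
$|K_{R+\pi\beta r}(0)-K_R(0)|\le Ct/R^2$. Hence
\[
 \E\sum_jp_j(r)\big(K_R(0)-K_R(x_j(r)-y_0)\big)\le Ct/R^2 .
\]
By (\ref{K}) each bracket is non-negative, and it is at least $1/(CR)$ for far $j$. So
$\E\,m(r)\le Ct/R$. $\square$

\medskip
We compare $p$ with its local average, using the last bound of (\ref{bounds}) as in
\cite{BY}. At a time $r\le t$, and for $t^{1/2}\le\eta\le t$, put
\[
 U_j=\sum_iK_\eta(x_i-x_j)p_i,\qquad
 \rho_j=\sum_iK_\eta(x_i-x_j)=1+\frac1\pi\im D_r(x_j+i\eta).
\]
By Lemma \ref{l-far}, the event $\mathcal G=\{\Delta_r(\eta)\le\eta^{-1/2}\}$ has probability
$1-O(t^{-3})$. On it, $|\rho_j-1|\le\eta^{-1/2}$ for all near $j$. The Cauchy--Schwarz
inequality then gives, on $\mathcal G$,
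\begin{equation}
 \sum_{j\ \rm near}\Big(p_j-\frac{U_j}{\rho_j}\Big)^2
 \le\sum_{j\ \rm near}\frac1{\rho_j}\sum_iK_\eta(x_i-x_j)(p_i-p_j)^2\le C\eta\,\mathcal E(r).
\label{smooth}
\end{equation}
This leads to an estimate of Nash type.

\begin{lemma}\label{l-nash}
For $t^{2/3}\le r\le t$ we have $\E|p(r)|^2\prec1/r$.
\end{lemma}
Proof - Let $w(r)=\E|p(r)|^2\le1$. Since $U_j\le K_\eta(0)$, (\ref{smooth}) shows that
$|p|^2\le m+|p|(C\eta\mathcal E)^{1/2}+2K_\eta(0)$ on $\mathcal G$. Therefore
\[
 w(r)\le C\eta\,\E\,\mathcal E(r)+\alpha\qquad(0\le r\le t),
\]
with $\alpha\prec1/\eta$ independent of $r$. Average this over $[r,r+\eta]$. By Proposition
\ref{p-flow}(iii), $w$ is non-increasing and
$w(r+\eta)\le C(w(r)-w(r+\eta))+\alpha$, that is
\[
 w(r+\eta)-\alpha\le\frac{C}{1+C}\,(w(r)-\alpha).
\]
To reach a given time $r\ge t^{2/3}$, take $\eta=r/\lceil\log^2t\rceil$ and iterate from
time $0$. $\square$

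\begin{lemma}\label{l-avg}
For $t/3\le s\le2t/3$ and $\eta\ge t^{3/4}$ we have
$\E\sup_{|y|\le R}|e_s(y,\eta)|\prec t^{-9/8}$.
\end{lemma}
Proof - Since $|\partial_ye_s|\le C\eta^{-2}$, it is enough to consider integer $y$. In
(\ref{err}) we have $\|\mathcal M(y)\|_q\le C_q\eta^{-3/2}$ for all $q$, so the maximum over
$O(R)$ values of $y$ has mean $\prec\eta^{-3/2}\le t^{-9/8}$. The integral in (\ref{err})
does not depend on $y$. Its last two terms have mean $\prec\eta^{-2}$ by Lemma \ref{l-far}.
For the first term, split the range at $t^{2/3}$ and $s/2$. Using $|p|\le1$ and Lemma
\ref{l-nash}, its mean is $\prec t^{-4/3}+t^{-3/2}+t^{-1/2}\eta^{-1}$. $\square$

\subsection{Reduction to the Cauchy Weight}

Proof of Proposition \ref{p-resp} - By Proposition \ref{p-flow}(iii) and Lemma
\ref{l-nash}, there is a deterministic $s\in[t/3,2t/3]$ with $\E\,\mathcal E(s)\prec t^{-2}$.
Let a bar denote quantities formed from the reversed path $r\mapsto x(t-r)$, to which all
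the lemmas apply. By Proposition \ref{p-flow}(i) and (ii),
\begin{equation}
 J_{0,t}(0,0)=\sum_j\bar p_j\,p_j,\qquad p=p(s),\quad\bar p=\bar p(t-s).
\label{split}
\end{equation}
Take $\eta=t^{3/4}$ and evaluate positions at time $s$. The difference in (\ref{first}) is
bounded, so at a cost $O(t^{-3})$ we may work on $\mathcal G\cap\{|\xi(t)|\le R\}$. We make
the following changes in (\ref{split}), recording the mean absolute error of each.
\begin{enumerate}
\item Drop the far indices. The error is at most $\E\,m(s)=O(t^{-3})$.
\item Replace $p_j$ by $U_j/\rho_j$. By (\ref{smooth}) and Lemma \ref{l-nash}, the error is
at most $(\E|\bar p|^2)^{1/2}(C\eta\,\E\,\mathcal E(s))^{1/2}\prec t^{-9/8}$.
\item Replace $U_j$ by $K_{\eta+\pi\beta s}(x_j-y_0)$. By Lemma \ref{l-avg}, the error is
$\prec t^{-9/8}$.
\item Replace $\rho_j$ by $1$ and $K_{\eta+\pi\beta s}$ by $K_{\pi\beta s}$. The error is
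$\prec\eta^{-1/2}t^{-1}+\eta t^{-2}$.
\item Restore the far indices. For these $K_{\pi\beta s}(x_j-y_0)=O(t/R^2)$, by
(\ref{bounds}).
\end{enumerate}
We are left with
\[
 \sum_j\bar p_jK_{\pi\beta s}(x_j-y_0)
 =K_{\pi\beta t}(\xi(t))+\bar e_{t-s}\big(-\xi(t),\pi\beta s\big).
\]
Lemma \ref{l-avg} for the reversed path now proves (\ref{first}).

The bound (\ref{first}) holds on every time interval. Together with
$|K_\eta-1/N|\le1/(\pi\eta)$, it gives $\E|J_{r,r'}(0,0)-1/N|\le C/(1+r'-r)$ for all
$r\le r'$. Substituting in (\ref{disp}), we get $\E|\xi(t)|\le C\sqrt t$. Hence
$\E|K_{\pi\beta t}(\xi(t))-K_{\pi\beta t}(0)|\le Ct^{-3/2}$, and (\ref{resp}) follows.
$\square$

\section{The Displacement}

We now integrate (\ref{logder}). The boundary condition is supplied by the Cauchy
ensemble (\ref{cauchy}). Put
\begin{equation}
 \ell_N(t)=\int_t^\infty\Big(K_{\pi\beta s}(0)-\frac1N\Big)ds
 =-\nu\log\big(1-e^{-2\pi^2\beta t/N}\big).
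\end{equation}

\begin{proposition}\label{p-finite}
If $t_{a+1}-t_a\ge\tau\ge1$ for all $a$, then uniformly in $N\ge2$
\begin{equation}
 \log Z=\sum_a\log\frac{M_N(f+\theta_a)}{M_N(f)}
 +\sum_{a<b}\theta_a\theta_b\,\ell_N(t_b-t_a)+O(\tau^{-1/9}).
\label{finite}
\end{equation}
\end{proposition}
Proof - For $n=1$ the formula is exact. For $n>1$ let $t_1\to-\infty$ at fixed $N$. The
gaps forget their initial values, so $Z$ tends to $M_N(f+\theta_1)/M_N(f)$ times the
function $Z$ for $t_2,\dots,t_n$. Integrate (\ref{logder}) from $-\infty$ to $t_1$, using
Proposition \ref{p-resp}. This adds
$\theta_1\sum_{a\ge2}\theta_a\ell_N(t_a-t_1)+O(|\theta_1|\tau^{-1/9})$ to the logarithm.
The result follows by induction on $n$. $\square$

\subsection{The Thermodynamic Limit}

We return to (\ref{sde}), started from $\mu_0$ and translated so that $x_0(0)=0$. Extend
the labels by $x_{j+N}=x_j+N$. By the partial fraction expansion of the cotangent, for
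$-N/2<j\le N/2$,
\begin{equation}
 dx_j=\sqrt2\,dB_j+\Big(\beta\lim_{k\to\infty}\sum_{0<|i-j|\le k}\frac1{x_j-x_i}
 +f\delta_{j,0}\Big)dt .
\label{inf}
\end{equation}
The infinite Dyson model is (\ref{inf}) for all $j\in\mathbb Z$, with independent $B_j$.
The initial configurations converge in law to the Palm version of the
$\mathrm{Sine}_\beta$ process of unit density (\cite{LV,VV}; see also \cite{QV}).

For $\beta\ge1$ and $f=0$, Tsai \cite{T} constructs a strong solution of the infinite
system. His hypotheses are met by any ordered initial configuration for which
$x_j-j=O(|j|^{3/4})$ and the squared gaps have bounded Ces\`aro means. His solution keeps
the first property locally uniformly in time. A force is included by Girsanov's theorem.

\begin{proposition}\label{p-limit}
For every $\beta>0$ the finite dimensional distributions of $x_0(t)$ converge as
$N\to\infty$, to those of a process $X(t)$. For $\beta\ge1$ this is the tagged particle in
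Tsai's solution started from the Palm measure.
\end{proposition}
Proof - Fix $T$. We first show that
\begin{equation}
 |x_j(t)-j|\le S(1+|j|)^{3/4}\qquad(j\in\mathbb Z,\ t\le T)
\label{rigid}
\end{equation}
holds with probability tending to one as $S\to\infty$, uniformly in $N$.

At time $0$ take $y\ge2$ and $\eta=\sqrt y$. The integral
$\int_0^y(1+\pi^{-1}\im D(v+i\eta))\,dv$ is the sum over $j\in\mathbb Z$ of the harmonic
measure of $[0,y]$ seen from $x_j+i\eta$. That measure differs from the indicator of
$x_j\in[0,y]$ by at most $C\eta y/((\eta+r_j)(y+r_j))$, where $r_j$ is the distance from
$x_j$ to $\{0,y\}$. The number of points within $r\ge1$ of a point $v$ is at most
$2r(\pi+|D(v+ir)|)$. Summing dyadically and using (\ref{local}), the number of points in
$[0,y]$ is $y+O(\sqrt y\log y)$ in every $L^q$. The same holds for $[-y,0]$, and a union
bound over integers $y$ gives (\ref{rigid}) at time $0$.

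For $f=0$, the identity (\ref{fb}) without tilt, applied to $x_j$, bounds all moments of
$\sup_{t\le T}|x_j(t)-x_j(0)|$ uniformly in $j$ and $N$. By the contraction property the
force moves each particle by at most $|f|T$. This proves (\ref{rigid}). The same moment
bounds, with the ergodic theorem for the gaps, show that the Palm measure satisfies
Tsai's hypotheses.

Now couple the initial data so that they converge almost surely, and use the same $B_j$
throughout. Let $x,x'$ be the systems of sizes $N\le N'$, where $N'=\infty$ is allowed if
$\beta\ge1$. Work on the event that both satisfy (\ref{rigid}) initially, and stop when
either violates it. Let $\chi(v)=\chi_0(v/L)/(1+v^2)$, where $0\le\chi_0\le1$ is smooth,
compactly supported and equal to one on $[-1,1]$. Put $d=x'-x$, $x^\sigma=x+\sigma d$ and
\[
 Y=\sum_j\Big|\int_{x_j}^{x_j'}\chi\Big|=\sum_j|d_j|\int_0^1\chi(x_j^\sigma)\,d\sigma .
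\]
For large $N$ only indices with a common noise contribute, and for these $d_j$ is
absolutely continuous. Apply It\^o's formula, write differences as integrals over $\sigma$,
and use $(d_i-d_j)\operatorname{sgn}d_j\le|d_i|-|d_j|$. The drift of $Y$ is then at most
\[
 \int_0^1\sum_j|d_j|\bigg[\chi''(x_j^\sigma)+\beta\sum_{i\ne j}
 \frac{\chi(x_i^\sigma)-\chi(x_j^\sigma)-\chi'(x_j^\sigma)(x_i^\sigma-x_j^\sigma)}
 {(x_i^\sigma-x_j^\sigma)^2}\bigg]d\sigma ,
\]
the inner sum being a principal value.

The configuration $x^\sigma$ also obeys (\ref{rigid}). With $v=1+|x_j^\sigma|$, the bracket
is $O_S(v^{-2})$ uniformly in $L\ge1$. Indeed there are $O_S(v)$ terms with
$|x_i^\sigma-x_j^\sigma|\le v/2$, each $O(v^{-4})$ by Taylor's theorem. Over the remaining
$i$, the sums of $\chi(x_i^\sigma)$, of $(x_i^\sigma-x_j^\sigma)^{-2}$ and of
$(x_i^\sigma-x_j^\sigma)^{-1}$ are all $O_S(1)$; in the last, pair $i$ with $-i$ for large
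$|i|$. So the drift is at most $C_S(Y+L^{-1/4})$, and Gronwall's inequality gives
\[
 \E\,Y(t)\le C_{S,T}\big(\E\,Y(0)+L^{-1/4}\big).
\]
Let $N\to\infty$, then $L\to\infty$, then $S\to\infty$. We conclude that
$x_0'(t)-x_0(t)\to0$ in probability. $\square$

\medskip
We can now state the main result, of which (\ref{main}) is the case $n=1$.

\begin{proposition}\label{p-main}
Let $\beta>0$, let $f,\theta_1,\dots,\theta_n$ be real, and put $\Theta=\sum_a\theta_a$.
Suppose that $t_1\ge\tau$ and $t_{a+1}-t_a\ge\tau$ for all $a$, where $\tau\ge1$. Then
\begin{multline}
 \E\exp\sum_{a=1}^n\theta_aX(t_a)
 =A(\Theta)\prod_{a=1}^n\frac{A(f+\theta_a)}{A(f)}\,(2\pi^2\beta t_a)^{\nu(\Theta+f)\theta_a}\\
 \times\prod_{a<b}\big(2\pi^2\beta(t_b-t_a)\big)^{-\nu\theta_a\theta_b}\;e^{O(\tau^{-1/9})}.
\label{multi}
\end{multline}
The implied constant depends only on $\beta$ and on a bound for $|f|+\sum_a|\theta_a|$.
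\end{proposition}
Proof - At finite $N$ the displacement is $u(x(t))-u(x(0))$ plus the independent motion of
the centre of mass. The latter contributes a factor tending to one. Since
$\mu_0=M_N(f)e^{-fu}\mu_f$, the remaining factor is $M_N(f)Z$, where $Z$ carries the
additional parameter $-\Theta-f$ at time $0$. Apply (\ref{finite}), together with
\[
 M_N(\theta)\sim A(\theta)N^{\nu\theta^2/2},\qquad
 \ell_N(t)=\nu\log N-\nu\log(2\pi^2\beta t)+o(1).
\]
The coefficient of $\nu\log N$ is
\[
 \tfrac12\Theta^2+\sum_a\big(f\theta_a+\tfrac12\theta_a^2\big)-(\Theta+f)\Theta
 +\sum_{a<b}\theta_a\theta_b=0,
\]
and the other terms give the right-hand side of (\ref{multi}). The same calculation with
$2\theta_a$ gives uniform integrability, so Proposition \ref{p-limit} identifies the limit
with the left-hand side. $\square$

\subsection{Cumulants and the Scaling Limit}

\begin{proposition}\label{p-cum}
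Let $\mathcal A=\log A$. As $t\to\infty$,
\begin{align}
 \E X(t)&=\nu f\log(2\pi^2\beta t)+\mathcal A'(f)+O(t^{-1/10}),\label{mean}\\
 \operatorname{Var}X(t)&=2\nu\log(2\pi^2\beta t)+\mathcal A''(0)+\mathcal A''(f)+O(t^{-1/10}).
\label{var}
\end{align}
For $k\ge3$ the $k$th cumulant is $\mathcal A^{(k)}(0)+\mathcal A^{(k)}(f)+O(t^{-1/10})$.
\end{proposition}
Proof - Let $\mathcal R(\theta)$ be the relative error in (\ref{main}). It is analytic on
the square $|\operatorname{Re}\theta|,|\im\theta|\le1$. There it is $O(t^\nu)$, because
$|\E e^{\theta X}|\le\E e^{X\operatorname{Re}\theta}$, while on the real axis it is
$O(t^{-1/9})$. Apply the two constants theorem in the upper and lower halves of the square.
On a small disc about $0$, independent of $t$, it gives $\mathcal R=O(t^{-1/10})$. Take
logarithms and use Cauchy's formula. $\square$

\medskip
Thus $\E X(t)\sim\frac12f\operatorname{Var}X(t)$ for every $f\ne0$, and the leading term
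of the variance does not depend on $f$. This is the Einstein relation, with no restriction
to weak forces. In terms of Euler's constant $\gamma$ and the trigamma function $\psi'$,
the constant in the variance at $f=0$ is
\begin{equation}
 2\mathcal A''(0)=2\nu\bigg[\gamma+\sum_{j=1}^\infty
 \Big(\frac\beta2\,\psi'\Big(1+\frac{\beta j}2\Big)-\frac1j\Big)\bigg].
\end{equation}

\begin{proposition}
Let $t_1,\dots,t_n$ depend on $T\to\infty$ in such a way that $\log t_a/\log T\to\alpha_a>0$
and $\log|t_a-t_b|/\log T\to\alpha_{ab}>0$ for $a\ne b$. Put $\alpha_{aa}=0$. Then the
variables
\[
 \frac{X(t_a)-\nu f\log t_a}{\sqrt{\nu\log T}}
\]
converge jointly to a centred Gaussian vector with covariance $\alpha_a+\alpha_b-\alpha_{ab}$.
\end{proposition}
Proof - Replace $\theta_a$ by $\theta_a/\sqrt{\nu\log T}$ in (\ref{multi}). The amplitudes
tend to one, and the joint moment generating function tends to
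$\exp\frac12\sum_{a,b}\theta_a\theta_b(\alpha_a+\alpha_b-\alpha_{ab})$. $\square$

\medskip
If the $t_a$ are distinct fixed multiples of $T$, the covariance is $1+\delta_{a,b}$. So
for every $\beta$ the scaling limit has no continuous version.

\subsection{The Special Case $\beta=2$}

Here the product (\ref{A}) telescopes in terms of the Barnes function, giving
$A(\theta)=G(2+i\theta/2\pi)\,G(2-i\theta/2\pi)$. For $f=0$ we obtain
\begin{align}
 \E\,e^{\theta X(t)}&=\big|G(2+i\theta/2\pi)\big|^4\,(4\pi^2t)^{\theta^2/2\pi^2}
 \big(1+O(t^{-1/9})\big),\\
 \operatorname{Var}X(t)&=\frac1{\pi^2}\big(\log4\pi^2t+\gamma+1\big)-\frac16+O(t^{-1/10}).
\end{align}
The logarithmic growth is the result of \cite{S}. The term $-1/6$ is familiar from the
static comparison between the variance of an ordered eigenvalue and the number variance
\cite{TRK}.

\section{Conclusions}

We have found the large time generating function of a tagged particle in the Dyson model,
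for all $\beta>0$ and all constant forces. Its mean and variance grow logarithmically, and
all higher cumulants converge to explicit constants. The Cauchy ensemble entered twice. Its
normalisation fixed the amplitudes, and the identity (\ref{close}) in its coordinate fixed
the powers of time. Uniformity in $N$ of the estimate (\ref{resp}) is what allowed the two
to be joined.

We do not expect the exponent $1/9$ to be optimal. For $\beta<1$ the infinite system has
been understood as the limit in Proposition \ref{p-limit}. At finite $N$ the configuration
seen from the driven particle relaxes to (\ref{cauchy}). One expects that in the infinite
system it relaxes to the scaled form of that ensemble, the Hua--Pickrell process with
complex parameter, but we have not addressed this question.

\end{document}
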